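# Noncollapsed PIC1 limit spaces of dimension at least four are locally bi-Lipschitz to smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** McLeod and Topping proved that every noncollapsed $\mathrm{IC}_1$-limit space is homeomorphic to a smooth manifold by a locally bi-Hölder map. We show that in every dimension $n\ge4$ the homeomorphism can be chosen locally bi-Lipschitz, including at all singular points. We also obtain charts with uniform constants and a bi-Lipschitz stability theorem. In dimension three we obtain the last two results under a sectional curvature bound, and every Hölder exponent below one under a Ricci bound.

## 1. Introduction

Write $\mathrm K_{\mathrm{IC}_1}\ge-\kappa$ if every degenerate complex two-plane has complex sectional curvature at least $-\kappa$; see [MT, §2]. A lower bound on the curvature operator implies such a bound. In dimension three the condition is equivalent to $\mathrm{Ric}\ge-2\kappa$.

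An *$\mathrm{IC}_1$-limit space of dimension $n\ge3$* is a pointed Gromov–Hausdorff limit $(X,d)$ of complete connected $n$-manifolds $(M_i,g_i,x_i)$ with $\mathrm K_{\mathrm{IC}_1}\ge-\alpha_0$ and $\operatorname{Vol}B(x_i,1)\ge v_0>0$.

### Previous results

McLeod and Topping [MT, Theorem 1.6] proved that $X$ is homeomorphic to a smooth manifold by a locally bi-Hölder map. They built on [ST, Ho, BCW, La, MT3]. The underlying smoothing theory has since been extended to Kato-type bounds [Le] and to other curvature cones [DHP].

Their homeomorphism is the identity map of a manifold carrying a Ricci flow, and its Hölder exponent can be arbitrarily small. For example, take the cone $|z|^{2\beta-2}|dz|^2$, $0<\beta<1$, times $\mathbb R^{n-2}$. Its self-similar flow is smooth in $z$, whereas $d(0,z)=|z|^\beta/\beta$.

Better charts are known near *regular* points, where the tangent cones are Euclidean:

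- Cheeger and Colding [CC2] obtained bi-Hölder charts with exponent close to one in noncollapsed Ricci limits.
- The recent preprint [O] obtains bi-Lipschitz charts, with a dimensional constant, in noncollapsed RCD spaces.
- Almost isometric charts in Alexandrov spaces go back to [BGP].

These results do not cover general singular points. For surfaces, bi-Lipschitz parametrizations that include the singular points are given in [BL].

Perelman claimed that the homeomorphisms in his stability theorem for Alexandrov spaces can be chosen bi-Lipschitz (see [KLP]). I know of no published proof, even for limits of three-manifolds. Finally, He and Lee [HL] proved that a complete manifold with $n\ge4$, $\mathrm K_{\mathrm{IC}_1}\ge0$ and Euclidean volume growth is diffeomorphic to $\mathbb R^n$.

### New results

**Theorem A.** *Let $(X,d)$ be an $\mathrm{IC}_1$-limit space of dimension $n$. There are a smooth complete Riemannian $n$-manifold $(M,\bar g)$ and a homeomorphism $\Phi:M\to X$ with the following property. For every compact $K\subset M$ there is $C$ such that, for distinct $p,q\in K$ and $\delta=d_{\bar g}(p,q)$:*

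1. *If $n\ge4$, then $C^{-1}\delta\le d(\Phi p,\Phi q)\le C\delta$.*
2. *If $n=3$, then*
$$C^{-1}\delta\, e^{-C\sqrt{\log_+(1/\delta)}}\le d(\Phi p,\Phi q)\le C\delta\, e^{C\sqrt{\log_+(1/\delta)}}.$$

In case 2, both $\Phi$ and $\Phi^{-1}$ are therefore locally Hölder with every exponent below one.

For the remaining results, say that a metric satisfies $(\mathrm C_\kappa)$ if
$$n\ge4\ \text{ and }\ \mathrm K_{\mathrm{IC}_1}\ge-\kappa,\qquad\text{or}\qquad n=3\ \text{ and }\ \sec\ge-\kappa .$$

**Theorem B (uniform charts).** *Given $n$ and $v>0$, there are $L,r_0>0$ with the following property. Suppose that $B(x_0,2)\Subset (M^n,g)$ satisfies $(\mathrm C_1)$ and $\operatorname{Vol}B(x_0,1)\ge v$. Then there is a smooth $L$-bi-Lipschitz embedding $B(x_0,r_0)\to\mathbb R^n$.*

*Moreover, for each $\delta>0$ there is $\eta=\eta(n,\delta)>0$ such that, if $\operatorname{Vol}B(x_0,r)\ge(1-\eta)\omega_nr^n$ for all $r\le1$, one can take $L=1+\delta$ and $r_0=r_0(n,\delta)$.*

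These charts pass to limit spaces by Arzelà–Ascoli. In particular, volume convergence and Bishop–Gromov give $(1+\delta)$-bi-Lipschitz charts around every regular point of such a limit.

**Theorem C (Lipschitz stability).** *Let $M_i^n$ be closed connected manifolds satisfying $(\mathrm C_1)$, $\operatorname{Vol}\ge v$ and $\operatorname{diam}\le D$, and converging to $X$ in the Gromov–Hausdorff sense. For large $i$ there are $L(n,v,D)$-bi-Lipschitz homeomorphisms $X\to M_i$ that are $\varepsilon_i$-isometries, with $\varepsilon_i\to0$.*

For $n=3$ this proves Perelman's claim for noncollapsing sequences of closed Riemannian three-manifolds.

**Corollary D.** *A complete connected manifold satisfying $(\mathrm C_0)$ and $\operatorname{Vol}B(x_0,r)\ge vr^n$ for all $r>0$ is $L(n,v)$-bi-Lipschitz homeomorphic to $\mathbb R^n$.*

The cones above show that $L$ must depend on $v$, since an $L$-bi-Lipschitz chart forces volume density at least $L^{-2n}$. I do not prove a bi-Lipschitz estimate for $n=3$ under a Ricci bound alone.

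### Method

We pull the Ricci flow back along the vector field
$$Z=-t\,(g+2t\,\mathrm{Ric})^{-1}\nabla R,$$
where $R$ is the scalar curvature. Along the trajectory starting at $x$, the rate of change of the pulled-back metric is controlled by $A=g+2t\,\mathrm{Ric}-\nabla^2u$. Here $u$ is the heat flow of a smoothing of $d(x,\cdot)^2/2$.

The tensor $A$ comes from Deruelle–Schulze–Simon [DSS] and Chan–Lee–Peachey [CLP], who used it to compare flows out of cones with expanding solitons. The new ingredients are the field $Z$ and the fact that, for $n\ge4$, the size of $A$ is summable over all scales at every point.

## 2. Conventions and quoted results

We identify symmetric two-tensors with endomorphisms and write $\Box=\partial_t-\Delta$. Distances and balls for $g(t)$ are denoted by $d_t$ and $B_t(x,r)$.

Applying $\mathrm K_{\mathrm{IC}_1}\ge-\kappa$ to the plane spanned by $e_1$ and $e_2+ie_3$ gives
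$$\sec(e_1,e_2)+\sec(e_1,e_3)\ge-2\kappa\quad\text{for all orthonormal }e_1,e_2,e_3. \tag{1}$$
This implies $\mathrm{Ric}\ge-(n-1)\kappa$.

We use three results on Ricci flow.

**(F1) Local existence** ([La], in the form [MT, Theorem 3.3]). Suppose that $D\ge1$, that $B(x_0,D+1)\Subset M$ has $\mathrm K_{\mathrm{IC}_1}\ge-1$, and that $\operatorname{Vol}B(x_0,1)\ge v$. Then there is a smooth Ricci flow on $B(x_0,D)\times[0,\tau]$, starting from the given metric, with
$$|\mathrm{Rm}|\le\Lambda/t,\qquad \operatorname{inj}\ge\sqrt{t/\Lambda},\qquad \mathrm K_{\mathrm{IC}_1}\ge-\Lambda.$$
The constants $\tau>0$ and $\Lambda\ge1$ depend only on $n,v,D$.

**(F2) Pyramid flow** [MT, Theorem 1.5]. Every $\mathrm{IC}_1$-limit space is isometric to $(M,d)$, where $M$ is a smooth manifold and $d$ induces its topology. There is a smooth Ricci flow on a set containing $B_d(x_0,k)\times(0,T_k]$ for all $k\in\mathbb N$, with $T_k>0$. On the $k$-th cylinder, $|\mathrm{Rm}|\le C_k/t$ and $\mathrm K_{\mathrm{IC}_1}\ge-\alpha_k$. Moreover $d_t\to d$ locally uniformly as $t\downarrow0$.

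**(F3) Balls and volumes** (Simon–Topping; see [MT, Lemmas A.1 and A.2]). If a smooth flow has $|\mathrm{Rm}|\le\Lambda/t$ on $B_0(x,r)\Subset N$, then
$$B_t\big(x,r-\beta(n)\sqrt{\Lambda t}\big)\subset B_0(x,r).$$
If also $r\ge2$, $\mathrm{Ric}\ge-(n-1)$ there, and $\operatorname{Vol}_0B_0(x,1)\ge v$, then $\operatorname{Vol}_tB_t(x,1)\ge c(n,v)>0$ for $t\le T(n,v,\Lambda)$.

We also use standard comparison geometry, Shi's local derivative estimates, Cheeger–Gromov compactness, and linear elliptic and parabolic theory.

## 3. Two estimates for a fixed metric

Let $\mathrm{Rm}(h)$ denote the action of curvature on symmetric tensors, normalized by $\mathrm{Rm}(g)=\mathrm{Ric}$. Estimates of the following kind are used in [DSS, CLP]. We prove the form we need.

**Lemma 1.** *If (1) holds with $\kappa\ge0$, then every symmetric tensor $h$ satisfies*
$$2\langle \mathrm{Rm}(h),h\rangle\le(R+C(n)\kappa)|h|^2.$$

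*Proof.* By adding a tensor of constant curvature $\kappa$, we may assume $\kappa=0$. Diagonalize $h$, with eigenvalues $h_i$, and put $K_{ij}=\sec(e_i,e_j)$. Then
$$R|h|^2-2\langle \mathrm{Rm}(h),h\rangle=2\sum_{i<j}K_{ij}(|h|^2-2h_ih_j)=2(P+Q),$$
where
$$P=\sum_{i<j}K_{ij}(h_i-h_j)^2,\qquad Q=\sum_kh_k^2\sum_{i<j,\ i,j\ne k}K_{ij}.$$
For any three distinct indices, labelled $1,2,3$,
$$\sum_{\rm cyc}K_{12}\big((h_1-h_2)^2+h_3^2\big)=\tfrac12\sum_{\rm cyc}(K_{12}+K_{13})(h_1-h_2-h_3)^2\ge0.$$
Summing over all triples gives $(n-2)P+Q\ge0$. This settles $n=3$.

If $n\ge4$, then (1) gives $\sum_{j\ne i,k}K_{ij}\ge0$ whenever $i\neq k$, so $Q\ge0$. Hence $(n-2)(P+Q)\ge(n-3)Q\ge0$. ∎

For a function of a positive variable $r$, write $\|\cdot\|_{(p)}$ for the $L^p(dr/r)$ norm on its interval of definition.

**Lemma 2.** *Let $x\in(N^n,g)$, $\rho=d(x,\cdot)$ and $B_r=B(x,r)$. Suppose that $B_{100}\Subset N$, that (1) holds there with $\kappa\in[0,1]$, and that $\operatorname{Vol}B_1\ge v$. Put*
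$$\theta=(\omega_n-3^{-n}\operatorname{Vol}B_3)_+ .$$
*In each case below there is $u_0\in C^\infty(B_7)$, equal to $\rho^2/2$ near $x$, with $\sup|u_0|+\int_{B_7}|\nabla u_0|^2\le C$, for which*
$$a(r)=r^{-n}\int_{B_r}|g-\nabla^2u_0|,\qquad 0<r<3,$$
*satisfies the stated bound. Here $C=C(n,v)$.*

*(i) If $n\ge4$, or if $\sec\ge-\kappa$ on $B_{100}$, then $\|a\|_{(1)}\le C(\theta+\kappa)+\delta$ for any prescribed $\delta>0$.*

*(ii) If $n=3$, then $\|a\|_{(2)}\le C$.*

*Proof.* Put $f=\rho^2/2$. This function is locally semiconcave. Its distributional Hessian is therefore a measure with nonpositive singular part. The absolutely continuous part is the classical Hessian off the cut locus, which is a null set.

Along a minimizing unit-speed geodesic $\gamma$ from $x$, work in a parallel frame of $\dot\gamma^\perp$. The operator $S=\nabla^2\rho$ satisfies $S'+S^2+\mathcal K=0$, where $\langle\mathcal Ke,e\rangle=\sec(\dot\gamma,e)$ for unit $e$. Set $U=I-\rho S+\frac13\kappa\rho^2I$. Then $\rho U\to0$ as $\rho\to0$, and
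$$(\rho U)'=(I-\rho S)^2+\rho^2(\mathcal K+\kappa I). \tag{2}$$

By (1), the right side is *2-nonnegative*: its two smallest eigenvalues have nonnegative sum. Such operators form a closed convex cone, so $U$ is 2-nonnegative. In particular,
$$\mu=\big(n+\tfrac{n-1}3\kappa\rho^2\big)\,d\mathrm{vol}-\Delta f$$
is a nonnegative measure, whose absolutely continuous part has density $\operatorname{tr}U$.

Let $V(r)=\operatorname{Vol}B_r$. Testing against radial functions gives $(\Delta f)(B_r)=rV'(r)$ for almost every $r$. Hence
$$r^{-n-1}\mu(B_r)\le-(r^{-n}V)'+C\kappa r,$$
and therefore
$$\int_0^s\frac{\mu(B_r)}{r^{n+1}}\,dr\le\omega_n-s^{-n}V(s)+C\kappa\qquad(s<100). \tag{3}$$

*Case (i).* If $n\ge4$, then $U$ acts on a space of dimension at least three. Its ordered eigenvalues satisfy $b_2\ge|b_1|$, so $|b_j|\le b_{n-1}\le\operatorname{tr}U$ for all $j$. If instead $\sec\ge-\kappa$, then $U\ge0$ by (2). In both cases $|U|\le C\operatorname{tr}U$.

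Off the cut locus, $g-\nabla^2f$ annihilates $\dot\gamma$ and equals $I-\rho S$ on $\dot\gamma^\perp$. Its singular part is nonnegative, and so is bounded by its trace. Thus, as measures,
$$|g-\nabla^2f|\le C\mu+C\kappa\rho^2\,d\mathrm{vol}.$$
With $W=(\rho^{-n}-3^{-n})_+/n$, Fubini's theorem and (3) give
$$\int W\,d|g-\nabla^2f|\le C(\theta+\kappa).$$

Now mollify $f$ in finitely many charts and patch with a fixed partition of unity, leaving $f$ unchanged near $x$. The resulting smooth functions $f_j$ converge to $f$ uniformly and in $W^{1,2}(B_7)$. The errors in $\nabla^2f_j$ caused by the partition of unity and the Christoffel symbols tend to zero in $L^1$. By convexity of the norm,
$$\limsup_j\int W|g-\nabla^2f_j|\le\int W\,d|g-\nabla^2f|.$$
Take $u_0=f_j$ with $j$ large.

*Case (ii).* We replace $f$ at each scale by a solution of an elliptic equation, following the approach of [CC1, CJN]. Put
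$$r_k=2^{3-k},\qquad \nu=3\,d\mathrm{vol}-\Delta f,\qquad \eta_k=r_k^{-3}|\nu|(B_{4r_k})+r_k^2\qquad(k\ge0).$$
By (3) with $s=64$, we have $\sum_k\eta_k\le C$.

Fix $k$, rescale so that the radius $r_k$ becomes $1$, and write $\eta=\eta_k$. Then $\mathrm{Ric}\ge-2\eta$ on $B_{12}$ and $\operatorname{Vol}B_1\ge1/C$. Two standard tools are therefore available:

- the Sobolev inequality $\|w\|_{L^{3/2}}\le C\|w\|_{W^{1,1}}$ for $w\in W_0^{1,1}(B_4)$ [SC];
- a smooth cutoff $0\le\varphi\le1$, equal to $1$ on $B_2$ and supported in $B_3$, with $|\nabla\varphi|+|\Delta\varphi|\le C$ [CC1].

The integrated Bochner formula also gives $\|\nabla^2\varphi\|_{L^2}\le C$.

Let $w\in W^{1,2}_0(B_4)$ solve $\Delta w-w=\nu$, and put $h=f+w$. Then $\Delta h-h=3-f$. The weak maximum principle gives $|h|+|w|\le C$. Since $f$ is Lipschitz, $h\in W^{3,p}_{\rm loc}$ for all finite $p$. In particular $h\in C^2$.

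For a nondecreasing Lipschitz function $b$ with $b(0)=0$, testing the equation with $b(w)$ gives
$$\int b'(w)|\nabla w|^2+\int w\,b(w)\le\eta\,\sup|b(w)|.$$
Taking $b(s)=s$, and then approximations to $\operatorname{sign}s$, yields
$$\|w\|_{W^{1,2}}^2\le C\eta,\qquad \|w\|_{L^1}\le\eta.$$

Next we use a test function of Boccardo–Gallouët type. Put $\lambda=\|\nabla w\|_{L^1}+\eta$ and $b(s)=\operatorname{sign}(s)\big(1-(1+|s|/\lambda)^{-1/2}\big)$. By Cauchy–Schwarz and the Sobolev inequality,
$$\|\nabla w\|_{L^1}^2\le\int_{B_4}\frac{|\nabla w|^2}{(\lambda+|w|)^{3/2}}\int_{B_4}(\lambda+|w|)^{3/2}\le 2\eta\lambda^{-1/2}\cdot C\lambda^{3/2}.$$
Hence $\|\nabla w\|_{L^1}\le C\eta$.

Since $|\nabla f|^2=2f$ almost everywhere, the function
$$|\nabla h|^2-2h=2\langle\nabla f,\nabla w\rangle+|\nabla w|^2-2w$$
has $L^1$ norm at most $C\eta$. As $\Delta h=3+w$, Bochner's formula reads
$$\tfrac12\Delta(|\nabla h|^2-2h)=|\nabla^2h-g|^2+w+\langle\nabla h,\nabla w\rangle+\mathrm{Ric}(\nabla h,\nabla h).$$
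Integrating against $\varphi$ gives $\int_{B_2}|\nabla^2h-g|^2\le C\eta$.

Undo the rescaling, and call these functions $w_k,h_k,\varphi_k$. The function $\chi_k=\varphi_{k+1}-\varphi_{k+2}$ is supported in $B_{2r_k}\setminus B_{r_k/2}$. Choose $m$ so large that $f$ is smooth and $|g-\nabla^2f|\le\rho$ on $B_{r_m}$. On $B_8$ put
$$u_0=f+\sum_{k=0}^m\chi_kw_k=\varphi_{m+2}f+\sum_{k=0}^m\chi_kh_k.$$
This function is $C^2$, equals $f$ near $x$, and has the required $L^\infty$ and $W^{1,2}$ bounds. Moreover,
$$g-\nabla^2u_0=\varphi_{m+2}(g-\nabla^2f)+\sum_{k=0}^m\Big[\chi_k(g-\nabla^2h_k)-2\operatorname{sym}(d\chi_k\otimes dw_k)-w_k\nabla^2\chi_k\Big].$$
By Cauchy–Schwarz, the $k$-th bracket has $L^1$ norm at most $Cr_k^3\sqrt{\eta_k}$. Therefore
$$a(r)\le Cr+C\sum_{r_k\le2r}(r_k/r)^3\sqrt{\eta_k}.$$
Young's inequality for sequences gives $\|a\|_{(2)}\le C$. Finally, replace $u_0$ by a sufficiently close smooth approximation in $C^2(\overline{B_7})$, unchanged near $x$. ∎

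## 4. The main estimate

For a Ricci flow put $H=g+2t\,\mathrm{Ric}$. Wherever $H>0$, define
$$Z=-tH^{-1}\nabla R,\qquad E=\nabla Z-\mathrm{Ric}.$$
If $\Psi_t$ is a flow of $Z$, then $\partial_t\Psi_t^*g(t)=\Psi_t^*(\mathcal L_Zg-2\mathrm{Ric})$. So, for every nonzero vector $\xi$ at a point $p$,
$$\Big|\frac d{dt}\log|d\Psi_t(\xi)|_{g(t)}\Big|\le|E|(\Psi_tp,t). \tag{4}$$
The trajectories of $Z$ and the quantity $t|E|$ are invariant under parabolic rescaling.

**Proposition 3.** *Given $n\ge3$ and $\Lambda,v>0$, there are $T_0\in(0,1)$ and $C$ with the following property. Let $g(t)$, $t\in[0,T]$, be a smooth Ricci flow on $N^n$, with $T\le T_0$. Suppose that $B_0(x,100)\Subset N$ and $\operatorname{Vol}_0B_0(x,1)\ge v$. Suppose that on $B_0(x,100)$ the flow satisfies $|\mathrm{Rm}|\le\Lambda/t$ and (1), with $\kappa\in[0,1]$.*

*Then the trajectory $y(t)$ of $Z$ with $y(0)=x$ exists on $[0,T]$, and:*

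*(a) $d_0(x,y(t))\le C\sqrt t$, and $|d_t(x,\cdot)-d_0(x,\cdot)|\le C\sqrt t$ on $B_0(x,50)$.*

*(b) If $n\ge4$, or if $\sec_{g(0)}\ge-\kappa$ on $B_0(x,100)$, then*
$$\int_0^T|E|(y(t),t)\,dt\le C(\theta+\kappa+T),$$
*where $\theta\le\omega_n$ is defined for $g(0)$ as in Lemma 2.*

*(c) If $n=3$, then $\displaystyle\int_0^Tt\,|E|^2(y(t),t)\,dt\le C$.*

*Proof.* Constants depend only on $n,\Lambda,v$, and we decrease $T_0$ as needed. Write $\rho=d_0(x,\cdot)$ and $B_r=B_0(x,r)$.

**Step 1: geometry at scale $\sqrt t$.** The Ricci bound gives $g(t)\le e^{Ct}g(0)$. Together with (F3), this proves the second assertion of (a).

By (F3) and Bishop–Gromov, $\operatorname{Vol}_tB_t(z,\sqrt t)\ge ct^{n/2}$ for $z\in B_{20}$. The Cheeger–Gromov–Taylor estimate and Shi's estimates then give, on $B_{20}$,
$$\operatorname{inj}_{g(t)}\ge c\sqrt t,\qquad|\nabla^k\mathrm{Rm}|\le C_kt^{-1-k/2}. \tag{5}$$
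On the same set, $\frac12g\le H\le Cg$ and $|Z|\le Ct^{-1/2}$.

We next smooth $\rho$. Fix a smooth $\zeta\ge0$, equal to $1$ near $0$ and vanishing on $[1/2,\infty)$. For $z\in B_{10}$, let $\sigma_0(z,t)$ be the average of $\rho(z')$ with respect to the measure
$$\zeta\big(d_t(z,z')^2/(c^2t)\big)\,d\mathrm{vol}_t(z'),$$
where $c$ is small. On the support of this measure, the distance estimate gives $|\rho(z')-\rho(z)|\le C\sqrt t$. Subtract the value of $\rho$ at the point under consideration and differentiate the normalized kernel. By (5),
$$|\sigma_0-\rho|\le C\sqrt t,\qquad|\nabla\sigma_0|\le C,\qquad|\nabla^2\sigma_0|+|\partial_t\sigma_0|\le Ct^{-1/2}.$$

For a suitable constant $C_1$, the function $\sigma=\sigma_0+C_1\sqrt t$ obeys bounds of the same form, and also
$$(\partial_t+\Delta)\sigma\ge0.$$
It extends continuously by $\rho$ to $t=0$. We may assume $|\sigma-\rho|\le\frac12$.

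The field $Z$ is smooth up to $t=0$. As long as $y(t)\in B_{10}$, we have $\frac d{dt}\sigma(y(t),t)\le Ct^{-1/2}$. Thus $\rho(y(t))\le C\sqrt t$. This proves that $y$ exists on $[0,T]$ and completes (a).

**Step 2: a heat flow.** Take $u_0$ from Lemma 2(i), with $\delta=T$, to prove (b). Take it from Lemma 2(ii) to prove (c). Put $p=1$ or $p=2$, respectively.

Choose a smooth domain $\Omega$ with $B_6\Subset\Omega\Subset B_7$. Multiply $u_0$ by a cutoff with values in $[0,1]$ that equals $1$ on $B_6$ and has compact support in $\Omega$. Solve $\Box u=0$ on $\Omega\times[0,T]$ with this initial value and zero boundary values. The solution is smooth, and $|u|\le C$. Set
$$A=H-\nabla^2u.$$

Both $\mathrm{Ric}$ and $\nabla^2u$ solve the Lichnerowicz heat equation [CLN, Chapter 2]:
$$\partial_th=\Delta h+2\mathrm{Rm}(h)-\mathrm{Ric}\circ h-h\circ\mathrm{Ric}. \tag{6}$$
The right side vanishes for $h=g$, and $\partial_tH=2t\,\partial_t\mathrm{Ric}$. Hence $H$ and $A$ solve (6) as well. It follows that
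$$\Box|A|^2=-2|\nabla A|^2+4\langle\mathrm{Rm}(A),A\rangle.$$
By Lemma 1, Kato's inequality and $R\ge-C$, each function $w=(|A|^2+\epsilon^2)^{1/2}$ with $\epsilon>0$ satisfies
$$\Box w\le(R+C)w. \tag{7}$$

**Step 3: integral estimates.** Let $\psi\ge0$ be smooth and nonincreasing, with $\psi=0$ on $[5,\infty)$. Then $\psi(\sigma)$ has compact support in $B_6$, and
$$(\partial_t+\Delta)\psi(\sigma)\le C|\psi''(\sigma)|.$$
Suppose that $w\ge0$ satisfies $\Box w\le(R+C)w-q$. Since $\partial_t\,d\mathrm{vol}=-R\,d\mathrm{vol}$, the scalar curvature terms cancel. Integration by parts gives
$$\frac d{dt}\int\psi(\sigma)w+\int\psi(\sigma)q\le C\int(\psi+|\psi''|)(\sigma)\,w. \tag{8}$$

Let $\psi_j$ be a fixed nonincreasing cutoff, equal to $1$ on $(-\infty,j]$ and to $0$ on $[j+1,\infty)$. We have
$$\Box u^2=-2|\nabla u|^2,\qquad\Box|\nabla u|^2=-2|\nabla^2u|^2.$$
Using (8) with $w=u^2$ and $\psi_4$ gives $\int_0^T\!\int_{\{\sigma\le4\}}|\nabla u|^2\le C$. Using it again with $w=|\nabla u|^2$ and $\psi_3$ gives $\int_0^T\!\int_{\{\sigma\le3\}}|\nabla^2u|^2\le C$. Since $|H|\le C$,
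$$\int_0^T\!\!\int_{\{\sigma\le3\}}|A|\le C. \tag{9}$$

Now fix $0<r\le\sqrt T$ and take $\psi(s)=e^{-s/r}\psi_2(s)$. Then
$$\psi+|\psi''|\le2r^{-2}\psi+Cr^{-1}e^{-1/r}\mathbf 1_{[2,3]},\qquad 0\le-\psi'(s)\le Cr^{-1}e^{-s/r}.$$
Apply (8) to the functions in (7), use Gronwall's inequality on $[0,r^2]$, and let $\epsilon\to0$. With (9) we obtain
$$\sup_{t\le r^2}\int\psi(\sigma)|A|\,d\mathrm{vol}_t\le C\int\psi(\rho)|g-\nabla^2u_0|\,d\mathrm{vol}_0+Cr^{-1}e^{-1/r}. \tag{10}$$
By Fubini's theorem, the integral on the right equals $\int_0^3(-\psi'(s))\,s^na(s)\,ds$.

Define
$$\alpha(t)=\big(|A|+\sqrt t\,|\nabla A|+t|\nabla^2A|\big)(y(t),t).$$
For $t=r^2$, consider the cylinder $B_t(y(t),cr)\times[(1-c^2)t,t]$. On it $\sigma\le Cr$, so $\psi(\sigma)\ge1/C$. After rescaling by $r$, (5) shows that (6) is a uniformly parabolic linear system there, with uniformly smooth coefficients in normal coordinates. The interior $L^1$-to-$C^2$ estimate and (10) give
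$$\alpha(r^2)\le C\int_0^3(s/r)^{n+1}e^{-s/r}a(s)\,\frac{ds}s+Cr^2.$$
Here we used $r^{-n-1}e^{-1/r}\le Cr^2$. Young's inequality on the multiplicative group $(0,\infty)$ yields
$$\|\alpha\|_{(p)}\le C\big(\|a\|_{(p)}+T\big). \tag{11}$$

**Step 4: two cancellations.** The contracted Bianchi identity gives $\operatorname{div}H=t\nabla R=-HZ$. We also have
$$\operatorname{div}\nabla^2u=\nabla\Delta u+\mathrm{Ric}(\nabla u). \tag{12}$$
Along $y(t)$, therefore,
$$\frac12\frac d{dt}|\nabla u|^2=\big\langle\operatorname{div}\nabla^2u+\nabla^2u(Z),\nabla u\big\rangle=-\big\langle\operatorname{div}A+AZ,\nabla u\big\rangle.$$
Since $\nabla u(x,0)=0$ and $|Z|\le Ct^{-1/2}$, the function $G(t)=t^{-1/2}|\nabla u|(y(t),t)$ satisfies
$$G(t)\le C\int_0^t(s/t)^{1/2}\alpha(s)\,\frac{ds}s.$$
Another application of Young's inequality gives
$$\|G\|_{(p)}\le C\|\alpha\|_{(p)}. \tag{13}$$

For the second cancellation, substitute $\nabla^2u=H-A$ in (12). This gives
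$$-t\nabla R=\mathrm{Ric}(\nabla u)+\operatorname{div}A-\nabla\operatorname{tr}A,$$
and so
$$Z=H^{-1}\mathrm{Ric}(\nabla u)+H^{-1}(\operatorname{div}A-\nabla\operatorname{tr}A).$$
Differentiate in a direction $\xi$. Since $H$ commutes with $\mathrm{Ric}$, we have $H^{-1}\mathrm{Ric}\,H=\mathrm{Ric}$. Hence
$$E\xi=-H^{-1}\mathrm{Ric}\,A\xi+\big(\nabla_\xi(H^{-1}\mathrm{Ric})\big)\nabla u+\nabla_\xi\big(H^{-1}(\operatorname{div}A-\nabla\operatorname{tr}A)\big).$$
By (5), $|\nabla H^{-1}|\le Ct^{-1/2}$ and $|\nabla(H^{-1}\mathrm{Ric})|\le Ct^{-3/2}$. Thus
$$t|E|(y(t),t)\le C\big(\alpha(t)+G(t)\big).$$
Together with (11), (13) and Lemma 2, this proves (b) and (c). ∎

## 5. Proof of Theorem A

Take $(M,d)$ and $g(t)$ from (F2), and fix a smooth complete metric $\bar g$ on $M$. In this section constants may depend on the compact sets under consideration.

**Local bounds.** The space $(M,d)$ is proper and $d_s\to d$ locally uniformly. So, for small $s$, the unit $g(s)$-balls centred in a given compact set lie in one fixed compact set. The lower Ricci bound gives $g(s)\ge\bar g/C$ there, by comparison with a fixed positive time. With Shi's estimates, we get on each compact set, for small $t$,
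$$H\ge\tfrac12g,\qquad|\nabla R|\le Ct^{-3/2},\qquad|Z|_{\bar g}\le Ct^{-1/2}. \tag{14}$$

For fixed $\ell\in(0,1)$ and small $s$ we have $B_s(x,\ell)\supset B_d(x,\ell/2)$. Hence $\operatorname{Vol}_sB_s(x,\ell)$ has a positive lower bound, uniformly for small $s$ and for $x$ in a compact set.

Choose $\ell$ small and rescale it to $1$. Proposition 3 then applies to the smooth flows $g(s+\cdot)$ at all such $x$, with constants independent of $s$ and $x$. The balls involved are compactly contained in one cylinder of (F2), so restricting to that cylinder does not change the relevant distances.

**Construction of $\Phi$.** By (14), there is a smooth $\chi:M\times(0,1]\to[0,1]$ with two properties:

- On a neighbourhood of its support, $Z$ is defined and $|Z|_{\bar g}\le t^{-3/4}$.
- On each compact subset of $M$, $\chi=1$ for all small $t$.

For instance, take $\chi(z,t)=\psi_1(t/\tau_*(z))$ with $\tau_*$ a sufficiently small smooth positive function.

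Extend $\chi Z$ by zero. Since $\bar g$ is complete, this field generates diffeomorphisms $\Phi_t$ of $M$, $t\in(0,1]$, with $\Phi_1=\mathrm{id}$. They satisfy
$$d_{\bar g}(\Phi_sp,\Phi_tp)\le4t^{1/4}\qquad(s\le t).$$
So $\Phi_t$ converges uniformly, as $t\downarrow0$, to a continuous map $\Phi$ that moves points by $\bar g$-distance at most $4$. In particular $\Phi$ is proper. It is also surjective, because any accumulation point of $\Phi_t^{-1}(z)$ as $t\downarrow0$ is a preimage of $z$.

**Estimates along trajectories.** Fix a compact set $K$. Let $K_1$ and $K_2$ be its closed $\bar g$-neighbourhoods of radii $1$ and $10$. In the original time variable, the vector field associated with $g(s+\cdot)$ is
$$Z^s=-(t-s)\big(g+2(t-s)\mathrm{Ric}\big)^{-1}\nabla R.$$
For small $t$ it obeys $|Z^s|_{\bar g}\le Ct^{-1/2}$ on $K_2$. It converges to $Z$ locally smoothly at positive times as $s\downarrow0$.

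Fix a small $\tau>0$. For $p\in K_1$, let $y^s$ be the trajectory of $Z^s$ with $y^s(\tau)=\Phi_\tau p$. By the speed bound, it exists on $[s,\tau]$ and stays in $K_2$. As $s\downarrow0$, we have $y^s(t)\to\Phi_tp$ for each $t>0$. The speed bound then also gives $y^s(s)\to\Phi p$.

Apply Proposition 3 at $x=y^s(s)$ and let $s\downarrow0$. By Fatou's lemma, uniformly for $p\in K_1$,
$$\int_0^\tau|E|(\Phi_tp,t)\,dt\le C\quad(n\ge4),\qquad\int_0^\tau t|E|^2(\Phi_tp,t)\,dt\le C\quad(n=3).$$
Integrate (4) from $t$ to $\tau$, using Cauchy–Schwarz when $n=3$. On $K_1$ this gives $L(t)^{-2}\bar g\le\Phi_t^*g(t)\le L(t)^2\bar g$, where
$$L(t)=C\quad(n\ge4),\qquad L(t)=Ce^{C\sqrt{\log(1/t)}}\quad(n=3).$$

**Distances.** Let $p,q\in K$ and $\delta=d_{\bar g}(p,q)$. Any path from $\Phi_tp$ to $\Phi_tq$ pulls back to a path from $p$ to $q$. The part of that path in $K_1$ has $\bar g$-length at least $\min(1,\delta)$. If $\delta\le1$, a minimizing $\bar g$-geodesic from $p$ to $q$ lies in $K_1$. Hence
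$$d_t(\Phi_tp,\Phi_tq)\ge\frac{\min(1,\delta)}{L(t)},\qquad d_t(\Phi_tp,\Phi_tq)\le L(t)\,\delta\quad\text{if }\delta\le1. \tag{15}$$

If $n\ge4$, let $t\downarrow0$ in (15). Since $K$ and $\Phi(K)$ are bounded, this proves assertion 1. It also shows that $\Phi$ is injective.

If $n=3$, let $s\downarrow0$ in Proposition 3(a). We obtain $d(\Phi p,\Phi_tp)\le C\sqrt t$ for $p\in K$. We also obtain $|d_t(x,z)-d(x,z)|\le C\sqrt t$ for $x\in K_2$ and $d(x,z)\le\ell$. Thus, if $d(\Phi p,\Phi q)\le\ell/2$ and $t$ is small,
$$\big|d_t(\Phi_tp,\Phi_tq)-d(\Phi p,\Phi q)\big|\le C\sqrt t. \tag{16}$$

If $\Phi p=\Phi q$, then (15) and (16) give $\min(1,\delta)\le C\sqrt t\,L(t)\to0$. So $\Phi$ is injective. For small $\delta$, uniform continuity of $\Phi$ on $K$ lets us use (16) with $t=\delta^4$:
$$\frac{\delta}{L(\delta^4)}-C\delta^2\le d(\Phi p,\Phi q)\le L(\delta^4)\,\delta+C\delta^2.$$
Since $\delta L(\delta^4)\to0$, this proves assertion 2 for small $\delta$. The remaining pairs are covered by compactness and injectivity.

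In both cases $\Phi$ is a proper continuous bijection, hence a homeomorphism. ∎

## 6. The uniform statements

**Proof of Theorem B.** Take the flow from (F1) with $D=1$. Choose $0<\ell\le\min(1/400,\Lambda^{-1/2})$. After rescaling $\ell$ to $1$, Proposition 3(b) applies at every $x\in B(x_0,1/4)$, with $\kappa=\Lambda\ell^2$. By Bishop–Gromov, its constants depend only on $n$ and $v$, and not on $\ell$.

Choose $0<T\le\min(T_0,\tau/\ell^2)$ and put $t_1=T\ell^2$. The flow of $Z$ from time $0$ to time $t_1$ is a smooth embedding $\Psi$ of $B(x_0,1/4)$. By (4), at each point $x$,
$$e^{-2J}g(0)\le\Psi^*g(t_1)\le e^{2J}g(0),\qquad J=C\big(\theta(x)+\Lambda\ell^2+T\big). \tag{17}$$
Here $\theta(x)=\big(\omega_n-(3\ell)^{-n}\operatorname{Vol}B(x,3\ell)\big)_+$.

Given $\delta'>0$, the curvature and injectivity radius bounds show that normal coordinates for $g(t_1)$ at $\Psi(x_0)$ distort lengths by a factor at most $1+\delta'$ on a ball of radius $c(n,\Lambda,\delta')\sqrt{t_1}$. Compose these coordinates with $\Psi$. We obtain a smooth embedding $F:B(x_0,r_1)\to\mathbb R^n$ with $F(x_0)=0$ and
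$$L^{-1}|\xi|\le|dF(\xi)|\le L|\xi|,\qquad L=(1+\delta')\sup_{B(x_0,r_1)}e^{J}.$$
The radius $r_1$ can be chosen in terms of $n,v,\ell,T,\delta'$ alone.

By lifting radial segments, we see that the image of $F$ contains the Euclidean ball of radius $r_1/L$ about $0$. On this convex set $F^{-1}$ is $L$-Lipschitz. Put $r_0=r_1/(3L^2)$. Then $F(B(x_0,r_0))$ lies in that Euclidean ball, and minimizing geodesics between points of $B(x_0,r_0)$ stay in $B(x_0,r_1)$. So $F$ is $L$-bi-Lipschitz on $B(x_0,r_0)$. Since $\theta\le\omega_n$, the first assertion follows.

For the second assertion take $v=\omega_n/2$. If $x\in B(x_0,\eta\ell)$, then $B(x,3\ell)\supset B(x_0,(3-\eta)\ell)$, so $\theta(x)\le C\eta$. Choose $\eta,\ell,T,\delta'$ small in terms of $n$ and $\delta$, and take $r_1\le\eta\ell$. Then $L\le1+\delta$. ∎

**Proof of Theorem C.** Bishop–Gromov bounds the volumes of unit balls from below. So (F1), with radius $D+1$, gives flows $g_i(t)$ on all of $M_i$ with uniform constants. As in (17), the flow of $Z$ gives $L_1$-bi-Lipschitz diffeomorphisms
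$$\Psi_i:(M_i,g_i(0))\to(M_i,g_i(t_1)),$$
where $L_1$ and $t_1$ depend only on $n,v,D$.

The metrics $g_i(t_1)$ have uniformly bounded diameter, curvature and curvature derivatives, and injectivity radius bounded below. A subsequence therefore converges smoothly to a closed manifold $(M,\bar g)$. Composing the convergence maps with $\Psi_i^{-1}$ gives $2L_1$-bi-Lipschitz diffeomorphisms $\Theta_i:(M,\bar g)\to(M_i,g_i(0))$.

By Arzelà–Ascoli, a further subsequence of the pulled-back distances $\Theta_i^*d_{M_i}$ converges uniformly to a distance $d_\infty$ that is $2L_1$-bi-Lipschitz to $d_{\bar g}$. The space $(M,d_\infty)$ is a Gromov–Hausdorff limit of the $M_i$, so it is isometric to $X$. Thus the maps $\Theta_i:X\to M_i$ are $4L_1^2$-bi-Lipschitz homeomorphisms whose additive distortion tends to zero.

This argument applies to every subsequence, so the conclusion holds for the whole sequence. ∎

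**Proof of Corollary D.** Apply Theorem B to $j^{-2}g$ and scale back. This gives $L$-bi-Lipschitz embeddings $B(x_0,jr_0)\to\mathbb R^n$ sending $x_0$ to $0$. A subsequence converges to an $L$-bi-Lipschitz embedding $M\to\mathbb R^n$. Its image is closed by completeness and open by invariance of domain, so it is all of $\mathbb R^n$. ∎
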